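\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
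\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\cha}{\operatorname{char}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Th}{\Theta^{\dag}_{\pi}}

\begin{document}

\title[Local characters in arbitrary characteristic]{Local characters of reductive groups over local fields of arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local character expansion at the identity, for complex and mod-$\ell$ representations, for every connected reductive group over every non-archimedean local field. It holds for test functions on the congruence quotients $K_n/K_{n+w}$ once $n$ exceeds a linear function of $w$. We deduce Vign\'eras's conjecture on the polynomial growth of fixed vectors, with no hypothesis on the field or the group. An example for $\Sp_4$ in characteristic $2$ shows that a linear restriction on $w$ cannot be avoided.
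\end{abstract}

\maketitle
\tableofcontents

\section{The local character expansion}

Throughout, $F$ is a non-archimedean local field of any characteristic, with integers $\fo$, uniformizer $\varpi$, and residue field of order $q$, a power of $p$. We take a connected reductive $F$-group $\bG$, with group of points $G$ and Lie algebra $\fg$. Choose a special vertex $x$ in the reduced building $\cB$. Its parahoric group scheme $\cK$ has Lie algebra $\fk\subset\fg$, group of points $K$, and congruence subgroups $K_n=\ker(K\to\cK(\fo/\varpi^n))$. For $1\le w\le n$ there is a canonical isomorphism
\[
\log:K_n/K_{n+w}\xrightarrow{\ \sim\ }\varpi^n\fk/\varpi^{n+w}\fk ,
\]
and these are compatible as $n$ and $w$ vary. Haar measures are normalized by $\meas(K_n)=\meas(\varpi^n\fk)=q^{-n\dim\fg}$. We write $[Y]$ for the indicator function of a set $Y$.

Representations are smooth, over an algebraically closed field $C$ of characteristic $\ell\ne p$, where $\ell=0$ is allowed. Identify the $p$-power roots of unity in $C$ with those in $\C$. An operator $g$ of $p$-power order on a finite-dimensional $C$-space $V$ then has a Brauer trace $\Br(g|V)\in\C$, the sum of its eigenvalues. Let $\pi$ be admissible, let $J\subset G$ be an open pro-$p$ subgroup, and let $f$ be a complex function on a finite quotient $J/J'$. Put
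\[
\Th(f)=\int_J f(g)\Br(g|\pi^{J'})\,dg .
\]
This is Tsai's lifted character \cite{Tsa25a}, restricted to the union of the open pro-$p$ subgroups. It is an invariant distribution. For $C=\C$ it is the usual character $\Theta_\pi$.

Fix a non-trivial continuous character $\psi:F\to\C^\times$. For $\phi\in C_c^\infty(\fg)$ set
\[
\hat\phi(\xi)=\int_\fg\phi(X)\psi(\xi(X))\,dX,\qquad \phi_n(X)=q^{n\dim\fg}\phi(\varpi^{-n}X),
\]
so that $\widehat{\phi_n}(\xi)=\hat\phi(\varpi^n\xi)$. For a lattice $L\subset\fg$, let $L^\perp$ be the set of $\xi\in\fg^*$ with $\psi\circ\xi$ trivial on $L$. The nilpotent cone $\cN\subset\fg^*$ is the closed set of those $\xi$ that vanish on the Lie algebra of some minimal parabolic $F$-subgroup. Let $\cD\subset\Z_{\ge0}$ be the set of half-dimensions of nilpotent orbits in the complex Lie algebra with the absolute root system of $\bG$.

\begin{definition}
A function $\phi$ on $\fg$ has {\bf width} $w\ge1$ if it is supported on $\fk$ and invariant under translation by $\varpi^w\fk$. A distribution $T$ on $\fg^*$ is {\bf homogeneous of degree} $d$ if $T(\Psi(t^2\,\cdot))=|t|^{-2d}T(\Psi)$ for all $t\in F^\times$ and $\Psi\in C_c^\infty(\fg^*)$. A {\bf chart} is an $F$-analytic isomorphism $\kappa$ from a neighborhood of $1\in G$ to a neighborhood of $0\in\fg$, with $\kappa(1)=0$ and $d\kappa_1=\mathrm{id}$.
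\end{definition}

For $w\le n$, the functions on $K_n/K_{n+w}$ are exactly the $\phi_n\circ\log$ with $\phi$ of width $w$. Our main result is the following.

\begin{theorem}\label{thm:main}
There is an integer $c\ge1$, depending only on the absolute rank of $\bG$, with the following property. Let $\pi$ be irreducible and admissible, with $\pi^{K_m}\ne0$ for some $m\ge1$. Then there is a unique distribution $T_\pi=\sum_{d\in\cD}T_{\pi,d}$ on $\fg^*$, with $T_{\pi,d}$ homogeneous of degree $d$, such that
\begin{equation}\label{eq:main}
\Th(\phi_n\circ\log)=T_\pi(\widehat{\phi_n})\qquad\text{if $\phi$ has width $w$ and $n\ge c(m+w)$.}
\end{equation}
Moreover:
\begin{enumerate}[label=(\roman*)]
\item Each $T_{\pi,d}$ is $G$-invariant, is supported on $\cN$, and takes rational values on indicator functions of open compact sets.
\item For every chart $\kappa$ and every $\phi\in C_c^\infty(\fg)$, we have $\Th(\phi_n\circ\kappa)=T_\pi(\widehat{\phi_n})$ for all large $n$.
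\end{enumerate}
\end{theorem}

In concrete terms, \eqref{eq:main} says that the character $\psi\circ\xi\circ\log$ of $K_n/K_{n+w}$ occurs in $\pi$ with multiplicity $T_\pi([\xi+(\varpi^n\fk)^\perp])$.

When $\cha(F)=0$, the expansion holds for all test functions near $1$. This is due to Howe \cite{How74} and Harish-Chandra \cite{HC99} for $C=\C$, and to Tsai \cite[Corollary 5]{Tsa25a} for lifted characters; see \cite{VW01} for $C$-valued characters. We use that result, and what Theorem \ref{thm:main} adds to it is a range that does not depend on $F$.

When $\cha(F)=p$, expansions are known for $\GL_n(D)$ and $\SL_n(D)$ \cite{Rod85,Lem04,Lem05}, and modulo $\ell$ for $\GL_n(D)$ and $\SL_2$ \cite{HV24,HV25}. For general groups the results we know of require $p$ to be large: see \cite{De02,AK07}, \cite[Theorem 9]{Tsa25a}, \cite{Tsa25b}, and the discussion in \cite{Tsa26}. For small $p$, Theorem \ref{thm:main} appears to be new even when $C=\C$. The classical argument does not apply there, since Howe's finiteness theorem for the Lie algebra can fail \cite{Wit15}. In fact the expansion on a full neighborhood of $1$ is false in general (Theorem \ref{thm:ex}). Reading an expansion through multiplicities of characters of small subgroups is an idea of \cite{How74,BM97}, also used in \cite{Tsa25b}.

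\begin{remark}
Suppose $\cN$ consists of finitely many orbits $\cO$, each with a convergent invariant integral $\mu_\cO$. This is so for semisimple groups in very good characteristic \cite{Mc04}. The $\mu_\cO$ then span the invariant distributions on $\cN$, and $T_\pi$ takes the familiar form $\sum c_\cO(\pi)\mu_\cO$. In general there can be infinitely many orbits, as happens for $\SL_2$ in characteristic $2$.
\end{remark}

The proof has two parts. In \S\ref{sec:unif} we show that the left side of \eqref{eq:main} is an exponential polynomial in $n$, on a range that is the same for all fields. In \S\ref{sec:close} this uniformity lets us import the exponents from a close field of characteristic $0$.

\section{Uniform behavior under dilation}\label{sec:unif}

An {\bf exponential polynomial} is a function $n\mapsto\sum_i f_i(n)z_i^n$ on $\Z$, with polynomials $f_i$ and $z_i\in\C^\times$. If it vanishes for all large $n$, it vanishes identically. Write
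\[
a_n(\pi,\phi)=\Th(\phi_n\circ\log).
\]

\begin{proposition}\label{prop:unif}
There is an integer $c\ge1$, depending only on the absolute rank of $\bG$, such that for $\pi$ and $m$ as in Theorem \ref{thm:main} and $\phi$ of width $w$, the sequence $a_n(\pi,\phi)$ agrees with an exponential polynomial for $n\ge c(m+w)$. If $\hat\phi$ vanishes on $\cN$, the sequence is zero in this range.
\end{proposition}

We first fix notation from Bruhat--Tits theory \cite{KP23}. Let $S$ be a maximal split torus whose apartment $\cA$ contains $x$, let $Z$ be the group of points of its centralizer, and let $\Phi$ be the relative root system. The valuation is normalized so that the set of affine roots is stable under $a\mapsto a\pm1$. The group $U_a$ of an affine root $a$ fixes exactly the half-apartment $a\ge0$ of $\cA$. The parahoric subgroup of a facet $\sigma$ is $G_\sigma$.

We use the Moy--Prasad groups $G_{y,r}$ built from the minimal congruent filtration of tori, so that $K_n=G_{x,n}$; see \cite[\S8]{Yu15} and \cite[Chapter 13]{KP23}. For $y\in\cA$ and $r>0$, the group $G_{y,r}$ is generated by a subgroup $Z_r\subset Z$ independent of $y$ and by the $U_a$ with $a(y)\ge r$. It has an Iwahori factorization for every positive system.

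\begin{proof}
Below, $c_1,c_2,\dots$ are positive integers depending only on $\Phi$. This suffices, as there are finitely many root systems of bounded rank.

\smallskip\noindent{\it Step 1: a finite resolution.}
Since $m$ is an integer, $J_\sigma:=G_{y,m+}$ depends only on the facet $\sigma$ containing $y$. It is normal in $G_\sigma$, and it is generated by the $J_y$ for the vertices $y$ of $\sigma$. Let $e_y$ be the projection of $\pi$ onto $\pi^{J_y}$.

We use the following form of the Schneider--Stuhler resolution \cite{SS97}, due to Meyer and Solleveld \cite[Definition 2.1 and Theorem 2.4]{MS10}. Suppose a $G$-equivariant family of idempotents $e_y$, indexed by vertices, satisfies:
\begin{enumerate}[label=(\alph*)]
\item $e_y$ and $e_{y'}$ commute when $y$ and $y'$ are adjacent;
\item $e_ye_ze_{y'}=e_ye_{y'}$ when $z$ is adjacent to $y$ and lies in the hull of $y$ and $y'$.
\end{enumerate}
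Then for every convex subcomplex $\Sigma\subset\cB$, the cellular chain complex of $\Sigma$ with coefficients $\sigma\mapsto(\prod_{y\in\bar\sigma}e_y)\pi$ resolves $\sum_{y\in\Sigma}e_y\pi$.

In our case (a) holds because $J_{y'}$ normalizes $J_y$. For (b), we may assume $y,y'\in\cA$, and we choose positive roots with $\alpha(y-y')\ge0$. An affine root with $a(z)>m$ has $\max(a(y),a(y'))>m$. So the positive and central factors of $J_z$ lie in $J_y$, and the negative factor lies in $J_{y'}$. This gives (b).

For $R\ge1$ let $\Sigma_R$ be the fixed locus of $K_R$ in $\cB$. These are finite convex $K$-stable subcomplexes that exhaust $\cB$. As $\pi$ is irreducible and $\pi^{J_x}\ne0$, the finite-dimensional spaces $\sum_{y\in\Sigma_R}\pi^{J_y}$ exhaust $\pi$. Put $\theta_\sigma(g)=\Br(g|\pi^{J_\sigma})$ if $g\in G_\sigma$ has $p$-power order modulo $J_\sigma$, and $\theta_\sigma(g)=0$ for all other $g\in G$. An element of $K$ stabilizing $\sigma$ lies in $G_\sigma$ and fixes $\sigma$ pointwise. Taking Brauer traces in the resolution, we get for each $f\in C_c^\infty(K_1)$
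\begin{equation}\label{eq:EP}
\Th(f)=\sum_{\sigma\subset\Sigma_R}(-1)^{\dim\sigma}\int_G f\,\theta_\sigma\qquad\text{for all large }R.
\end{equation}
Let $a(n,R)$ denote the right side for $f=\phi_n\circ\log$ and arbitrary $R\ge1$.

\smallskip\noindent{\it Step 2: passage to the apartment.}
Let $I\subset K$ be the Iwahori subgroup of a chamber of $\cA$. Averaging $\phi$ over $\Ad(I)$ affects neither $a(n,R)$ nor the hypotheses, so we take $\phi$ to be $I$-invariant. Every facet is $I$-conjugate to exactly one facet in $\cA$.

Let $\Lambda$ be the lattice spanned by the coroots of the non-multipliable roots. It lies in $X_*(S)$ by \cite[Th\'eor\`eme 7.2]{BT65}. For $\mu\in\Lambda$ put $t_\mu=\mu(\varpi)$. If $a$ has gradient $\alpha$, then $t_\mu U_at_\mu^{-1}=U_{a+\alpha(\mu)}$. Each facet of $\cA$ is uniquely $t_\mu\tau$, with $\tau$ in a finite set of representatives. We choose these so that $|\alpha(y-x)|\le c_1$ for all $y\in\tau$ and $\alpha\in\Phi$. Then
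\begin{equation}\label{eq:apt}
a(n,R)=\sum_\tau(-1)^{\dim\tau}\sum_{\mu:\ t_\mu\tau\subset\Sigma_R}[I:I\cap G_{t_\mu\tau}]\int_G(\phi_n\circ\log)\,\theta_{t_\mu\tau}.
\end{equation}

Choose $c_2$ so that each positive system $\Phi^+$ admits $\nu\in\Lambda$ with $c_1\le\alpha(\nu)\le c_2$ for all $\alpha\in\Phi^+$. Put
\[
N=m+c_1+c_2+1,\qquad M=N+w.
\]
Call a function on $\Z$ {\bf simple} if, on each of the ranges $j\ge M$ and $j\le-M$, it has the form $Az^j$ with $A\in\C$ and $z\in\C^\times$.

The facet $t_\mu\tau$ lies in $\Sigma_R$ exactly when every affine root with $a(x)\ge R$ is non-negative on it. This is a system
\begin{equation}\label{eq:trunc}
R-\alpha(\mu)\ge b_{\alpha,\tau}\quad(\alpha\in\Phi),\qquad |b_{\alpha,\tau}|\le c_1+1,
\end{equation}
with integers $b_{\alpha,\tau}$ independent of $R$.

The index in \eqref{eq:apt} is the product, over non-divisible $\alpha$, of the indices $[I\cap U_\alpha:I\cap t_\mu(G_\tau\cap U_\alpha)t_\mu^{-1}]$. This factor depends only on $\alpha(\mu)$. It is $1$ for $\alpha(\mu)<-c_1$. For $\alpha(\mu)>c_1$ it is a constant times $q^{\alpha(\mu)(\dim\fg_\alpha+2\dim\fg_{2\alpha})}$. So it is a simple function of $\alpha(\mu)$.

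\smallskip\noindent{\it Step 3: the integrals.}
Fix $\tau$ and a positive system $\Phi^+$. Let $n\ge M$, and let $\mu$ satisfy $\alpha(\mu)\ge0$ for $\alpha\in\Phi^+$. Let $U$ be the unipotent group of $\Phi^+$ and $P$ the opposite minimal parabolic. They extend to smooth closed subgroups $\cU,\cP\subset\cK$, and $\cP\times\cU\to\cK$ is an open immersion \cite[Proposition 2.1.8]{CGP15}. Hence $\fk=\fp\oplus\fu$ for their Lie algebras, and $K_n=(K_n\cap P)(K_n\cap U)$.

Take an $S$-equivariant isomorphism of $\fo$-schemes $e:\fu\to\cU$ as in Lemma \ref{lem:chart}(iii), and put $\eta=\theta_\tau\circ e$, a function on $\fu\otimes F$. We have $t_\mu^{-1}(K_n\cap P)t_\mu\subset K_n\subset J_\tau$, and $\theta_\tau$ is $J_\tau$-invariant. Giving $\fp$ and $\fu$ measure $1$, we therefore get
\begin{equation}\label{eq:term}
\int_G(\phi_n\circ\log)\,\theta_{t_\mu\tau}=\int_\fu\bar\phi(Y)\,\eta\bigl(\varpi^n\Ad(t_\mu)^{-1}Y\bigr)\,dY,
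\end{equation}
where $\bar\phi(Y)=\int_\fp\phi(X+Y)\,dX$. If $\hat\phi$ vanishes on $\cN$, then it vanishes on the annihilator of $\fp\otimes F$, so $\bar\phi=0$. This proves the last assertion of the proposition.

With $\nu$ as above,
\[
t_\nu(G_\tau\cap U)t_\nu^{-1}\subset K\cap U,\qquad t_\nu^{-1}(K_N\cap U)t_\nu\subset J_\tau .
\]
Thus $\eta\circ\Ad(t_\nu)^{-1}$ is a function on $\fu/\varpi^N\fu$. Consequently $\eta$ is supported on $\varpi^{-N}\fu$ and invariant under $\varpi^N\fu$.

Decompose $\fu=\bigoplus_{\alpha\in\Phi^+}\fu_\alpha$ into weight spaces. Write $\bar\phi$ and $\eta$ as finite sums of products of functions $\phi_\alpha$ on $\fu_\alpha/\varpi^w\fu_\alpha$ and $\eta_\alpha$ on $\varpi^{-N}\fu_\alpha/\varpi^N\fu_\alpha$. Then \eqref{eq:term} becomes a finite sum of products
\[
\prod_{\alpha\in\Phi^+}\beta_\alpha(n-\alpha(\mu)),\qquad \beta_\alpha(j)=\int_{\fu_\alpha}\phi_\alpha(Y)\eta_\alpha(\varpi^jY)\,dY .
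\]
For $j\ge M$ the function $\beta_\alpha$ is constant. For $j\le-M$ it equals $\phi_\alpha(0)\,q^{j\dim\fg_\alpha}\int\eta_\alpha$. So $\beta_\alpha$ is simple.

\smallskip\noindent{\it Step 4: summation.}
Partition $\Lambda$ by the signs of the $\alpha(\mu)$, and use one positive system on each part. Split the domain of each simple function into its two tails and the remaining single points. For $n\ge M$ this writes $a(n,R)$ as a fixed finite linear combination of sums $\sum_\mu\chi(n,\mu)$. Here $\chi:\Z\times\Lambda\to\C^\times$ is a homomorphism, and $\mu$ runs over the solutions of a system of inequalities $l\ge b$, with $|b|\le M$ and $l$ among
\[
\pm\alpha(\mu),\qquad\pm(n-\alpha(\mu)),\qquad R-\alpha(\mu).
\]
Each system contains all of \eqref{eq:trunc}. We may add the inequalities $R\ge0$ and $n\ge0$.

We apply Lemma \ref{lem:poly} twice. First fix $n\ge M$ and vary $R$. The constants in the inequalities are at most $2n$ in absolute value, so $a(n,R)$ is an exponential polynomial in $R$ for $R\ge c_3n$. By \eqref{eq:EP} it equals $a_n(\pi,\phi)$ for large $R$, hence for all $R\ge c_3n$. Next substitute $R=c_3n$ and vary $n$. The lemma shows that $a_n(\pi,\phi)=a(n,c_3n)$ is an exponential polynomial for $n\ge c_4M$. Since $M\le c_5(m+w)$, we are done.
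\end{proof}

\section{Close local fields}\label{sec:close}

We need Ganapathy's extension to all reductive groups of Kazhdan's isomorphism \cite{Kaz86}.

\begin{theorem}[{\cite[Proposition 6.2 and Corollary 6.3]{Gan19}, \cite[Theorem 4.1]{Gan22}}]\label{thm:Gan}
Suppose $\cha(F)=p$ and let $N\ge1$. There exist a local field $F'$ of characteristic $0$, a connected reductive $F'$-group $\bG'$ with the same absolute root datum as $\bG$, a special parahoric group scheme $\cK'$ of $\bG'$, and compatible isomorphisms
\[
\fo/\varpi^N\cong\fo'/\varpi'^N,\qquad \cK\otimes\fo/\varpi^N\cong\cK'\otimes\fo'/\varpi'^N ,
\]
with the following property. The resulting isomorphism $K/K_N\cong K'/K'_N$ extends to a bijection $K_N\backslash G/K_N\to K'_N\backslash G'/K'_N$ that induces an isomorphism of complex Hecke algebras.
\end{theorem}

When $K_N$ has measure $1$, the structure constants of the double coset basis are integers. So the Hecke algebras over $C$ are isomorphic too. We choose $\varpi'$ to correspond to $\varpi$.

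Define integers $r_k$ by $\sum_kr_kX^k=\prod_{d\in\cD}(X^2-q^{2d})$, and let $c$ be as in Proposition \ref{prop:unif}.

\begin{proposition}\label{prop:rec}
For any $F$, let $\pi$ and $m$ be as in Theorem \ref{thm:main}, let $\phi$ have width $w$, and let $u\in\fo^\times$. For $n\ge c(m+w)$ we have
\begin{equation}\label{eq:rec}
\sum_kr_k\,a_{n+k}(\pi,\phi)=0,\qquad a_n(\pi,\phi(u^2\,\cdot))=a_n(\pi,\phi).
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that $\cha(F)=0$. By \cite[Corollary 5 and Remark 12]{Tsa25a}, there are constants $c_\cO$, indexed by the nilpotent orbits, with $\Th(f)=\sum c_\cO\mu_\cO(\widehat{f\circ\exp})$ for all $f$ supported near $1$. By Lemma \ref{lem:chart},
\[
a_n(\pi,\phi)=\sum_\cO c_\cO\,\mu_\cO(\widehat{\phi_n})\qquad\text{for large }n.
\]
The distribution $\mu_\cO$ is homogeneous of degree $\frac12\dim\cO\in\cD$ \cite[\S3]{HC99}. Hence \eqref{eq:rec} holds for large $n$. By Proposition \ref{prop:unif}, both sides of each identity are exponential polynomials for $n\ge c(m+w)$. So the identities hold on that whole range.

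Now suppose $\cha(F)=p$, and fix $n\ge c(m+w)$. Apply Theorem \ref{thm:Gan} with $N=n+2|\cD|+w$. The simple Hecke module $\pi^{K_N}$ corresponds to an irreducible representation $\pi'$ of $G'$, which is admissible by \cite[II.2.8]{Vig96}. We have $\pi^{K_N}\cong\pi'^{K'_N}$ as representations of $K/K_N\cong K'/K_N'$. In particular $\pi'^{K'_m}\ne0$.

Transport $\phi$ to a function $\phi'$ along $\fk/\varpi^w\fk\cong\fk'/\varpi'^w\fk'$. For $w\le j\le N-w$, the number $a_j(\pi,\phi)$ is the average of
\[
\phi(\varpi^{-j}\log g)\Br(g|\pi^{K_{j+w}})
\]
over $g\in K_j/K_{j+w}$. The map $\log$ here is determined by the group scheme $\cK\otimes\fo/\varpi^N$. Therefore $a_j(\pi,\phi)=a_j(\pi',\phi')$ for these $j$. The same holds for $\phi(u^2\,\cdot)$ and $\phi'(u'^2\,\cdot)$, where $u'$ corresponds to $u$ modulo $\varpi^N$. The data $c$, $q$ and $\cD$ are the same for $\bG'$ as for $\bG$. So \eqref{eq:rec} at our given $n$ follows from the first case.
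\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\phi\in C_c^\infty(\fg)$ be arbitrary. Some $\phi_k$ has finite width, and $(\phi_k)_n=\phi_{k+n}$. So $a_n(\pi,\phi)$ is defined and satisfies \eqref{eq:rec} for large $n$. Hence there are unique sequences $A_d(n,\phi)$, for $d\in\cD$ and $n\in\Z$, with
\[
A_d(n+2,\phi)=q^{2d}A_d(n,\phi),\qquad a_n(\pi,\phi)=\sum_dA_d(n,\phi)\ \text{ for large }n.
\]
By uniqueness they are linear in $\phi$, unchanged under $\phi\mapsto\phi(u^2\,\cdot)$ for units $u$, and satisfy $A_d(0,\phi_n)=A_d(n,\phi)$. So $T_{\pi,d}(\hat\phi):=A_d(0,\phi)$ defines a distribution that is homogeneous of degree $d$.

If $\phi$ has width $w$, running the recurrence \eqref{eq:rec} backwards gives $a_n(\pi,\phi)=\sum_dA_d(n,\phi)$ for all $n\ge c(m+w)$. This is \eqref{eq:main}.

For uniqueness, let $T$ be a finite sum of homogeneous distributions. Then $n\mapsto T(\widehat{\phi_n})$ is an exponential polynomial, so
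\begin{equation}\label{eq:uniq}
T(\widehat{\phi_n})=0\ \text{ for each $\phi$ and all large $n$}\quad\Longrightarrow\quad T=0 .
\end{equation}

Part (ii) follows from Lemma \ref{lem:chart}. Apply it to the two charts $\kappa$ and $h\mapsto\Ad(g)\kappa(g^{-1}hg)$, and use the invariance of $\Th$. This gives $a_n(\pi,\phi\circ\Ad(g))=a_n(\pi,\phi)$ for large $n$, so each $T_{\pi,d}$ is invariant. The support statement follows from the last assertion of Proposition \ref{prop:unif}.

Finally, every open compact subset of $\fg^*$ is a finite disjoint union of cosets $Y=\xi+(\varpi^j\fk)^\perp$. For large $n$,
\begin{equation}\label{eq:mult}
\sum_dq^{2nd}\,T_{\pi,d}([Y])=T_\pi([\varpi^{-2n}Y])\in\Z_{\ge0},
\end{equation}
because this number is the multiplicity in $\pi$ of a character of $K_{2n+j}$. By Vandermonde's determinant, each $T_{\pi,d}([Y])$ is rational.
\end{proof}

\section{Growth of fixed vectors}

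Let $\cH$ be any smooth affine group scheme over $\fo$ with generic fiber $\bG$, and let $H_n$ be its congruence subgroups. This covers the congruence subgroups of every parahoric subgroup, and the Moy--Prasad groups $G_{y,r+n}$ \cite[\S8]{Yu15}.

\begin{corollary}\label{cor:dim}
There is an integer $n_0$, depending only on $\cH$ and $\cK$, with the following property. For $\pi$ and $m$ as in Theorem \ref{thm:main}, there are $h_0,h_1\in\Q[X]$ such that
\[
\dim_C\pi^{H_n}=h_i(q^n)\qquad\text{for all }n\ge cm+n_0\text{ with }n\equiv i\bmod2 .
\]
Both polynomials have degree $d(\pi):=\max\{d:T_{\pi,d}\ne0\}$. In particular the degree is independent of $\cH$, and is half the dimension of a complex nilpotent orbit.
\end{corollary}

The question is raised by Henniart and Vign\'eras in \cite{HV24}, and recorded as a conjecture of Vign\'eras in \cite[\S3]{Tsa25a}. It was settled for $\GL_n(D)$ and $\SL_2$ in \cite{HV24,HV25}, and in \cite[Corollary 10]{Tsa25a} when $\cha(F)=0$ or DeBacker's hypotheses hold. Meyer and Solleveld \cite{MS12} obtained upper bounds for general groups, also by means of the building. The dependence on parity is already present for $\SL_2$ \cite{HV25}.

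\begin{proof}
Let $\fh\subset\fg$ be the Lie algebra of $\cH$, and let $\phi=[\fh]/\meas(\fh)$, so that $\hat\phi=[\fh^\perp]$. Choose $k\ge1$ with $\varpi^k\fk\subset\fh\subset\varpi^{-k}\fk$. Then $\phi_k$ has width $2k$. By Lemma \ref{lem:chart}, $\phi_n\circ\log=[H_n]/\meas(H_n)$ for all $n$ beyond a bound independent of $\pi$. If also $n\ge k+c(m+2k)$, then \eqref{eq:main} gives
\[
\dim_C\pi^{H_n}=T_\pi([\varpi^{-n}\fh^\perp])=\sum_dq^{(n-i)d}\,T_{\pi,d}([\varpi^{-i}\fh^\perp]).
\]
This defines $h_i$, and it shows that $T_\pi\ne0$.

Divide \eqref{eq:mult} by $q^{2nd(\pi)}$ and let $n\to\infty$. We see that $T_{\pi,d(\pi)}$ is non-negative on open compact sets. Being non-zero, it is positive on all large lattices. Being homogeneous, it is then positive on every lattice. So $\deg h_i=d(\pi)$.
\end{proof}

\begin{remark}
Polynomiality also holds for irreducible admissible representations over any field of characteristic $\ne p$. Over the algebraic closure such a representation is admissible and finitely generated, so it has finite length \cite[II.5.10]{Vig96}.
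\end{remark}

\section{An example in characteristic two}

One would like to remove the restriction on the width in \eqref{eq:main}. We show that this is impossible, and that the linear shape of the restriction is correct. In this section $C=\C$, the residue field $k$ has characteristic $2$, $F=k((\varpi))$, $G=\Sp_4(F)$ and $K=\Sp_4(\fo)$.

\begin{theorem}\label{thm:ex}
There is a finite complex linear combination $D=\sum c_i\Theta_{\pi_i}$ of irreducible characters, with $\pi_i^{K_1}\ne0$, such that for every $n\ge1$:
\begin{enumerate}[label=(\roman*)]
\item $D$ vanishes on all functions on $K_n/K_{3n}$;
\item $D$ does not vanish on all functions on $K_n/K_{12n+4}$.
\end{enumerate}
Consequently $\sum c_iT_{\pi_i}=0$, although $D$ is non-zero in every neighborhood of $1$. For any chart $\kappa$ there is an $i$ with the following property: no finite sum $T$ of homogeneous distributions satisfies $\Theta_{\pi_i}(\phi\circ\kappa)=T(\hat\phi)$ for all $\phi$ supported near $0$.
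\end{theorem}

\begin{proof}
The consequences follow from (i), (ii), Lemma \ref{lem:chart} and \eqref{eq:uniq}. Indeed, if each $\pi_i$ had such a $T_i$, then (i) would force $\sum c_iT_i=0$, and $D$ would vanish near $1$. It remains to construct $D$.

\smallskip\noindent{\it Step 1: a function on $\Sp_4(k)$.}
Let $\epsilon(a)=(-1)^{\operatorname{Tr}_{k/\mathbb F_2}(a)}$. If $u\in\Sp_4(k)$ is unipotent with a single Jordan block and $v$ is a cyclic vector, put
\[
\theta(u)=\epsilon\bigl(\langle v,uv\rangle/\langle v,u^2v\rangle\bigr).
\]
Put $\theta=0$ on all other elements. (This is the function of the cuspidal local system on the regular unipotent class, cf.\ \cite{Lus84}, but we only need elementary properties.)

We check that $\theta$ is well defined. Since $u^4=1$, we have $\langle v,u^3v\rangle=\langle v,uv\rangle$, and so $\langle v,u^2v\rangle=\langle v,(u+1)^3v\rangle\ne0$. Let $s=u+u^{-1}$. Then $s^2=0$, $\langle v,usv\rangle=\langle v,u^2v\rangle$ and $\langle v,u^2sv\rangle=0$. Any other cyclic vector is $av$ with $a=a_0+a_1(u+1)$, where $a_0,a_1\in k[s]$ and $a_0$ is a unit. If $\bar a$ is the adjoint of $a$, then
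\[
a\bar a=a_0^2+(a_0a_1+a_1^2)s\in k^\times\bigl(1+(b+b^2)s\bigr)\quad\text{for some }b\in k .
\]
So the ratio changes by $b+b^2$, which $\epsilon$ kills.

Let $X_u$ be the group of transvections $z\mapsto z+t\langle z,z_0\rangle z_0$, $t\in k$, where $z_0$ spans the fixed line of $u$. They commute with $u$ and square to $1$. Multiplying $u$ by one of them preserves the Jordan type, the fixed line and $\langle v,u^2v\rangle$, and adds $t\langle v,z_0\rangle^2$ to $\langle v,uv\rangle$. Hence
\begin{equation}\label{eq:cusp}
\textstyle\sum_{u'\in X_u}\theta(uu')=0 .
\end{equation}
If $u$ lies in a maximal parabolic $Q$, then $X_u$ lies in its unipotent radical $U_Q$. So $\theta$ has sum zero on each coset of $U_Q$ in $Q$.

\smallskip\noindent{\it Step 2: a distribution.}
For a self-dual lattice $L\subset F^4$, let $\theta_L(g)=\theta(g|_{L/\varpi L})$ if $gL=L$, and $\theta_L(g)=0$ otherwise. Define
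\[
D_0(f)=\sum_L\int_Gf\,\theta_L\qquad(f\in C_c^\infty(G)).
\]
Each $L$ is $K$-conjugate to $t_\mu\fo^4$, where $t_\mu=\operatorname{diag}(\varpi^{\mu_1},\varpi^{\mu_2},\varpi^{-\mu_2},\varpi^{-\mu_1})$ and $\mu_1\ge\mu_2\ge0$. The simple roots take the values $\mu_1-\mu_2$ and $2\mu_2$. After conjugating $f$ by an element of $K$, the term of $L$ is
\begin{equation}\label{eq:Lterm}
\int_Kf(t_\mu gt_\mu^{-1})\,\theta(g\bmod\varpi)\,dg .
\end{equation}

Suppose $f$ is $K_N$-bi-invariant and supported on matrices with entries in $\varpi^{-N}\fo$. Suppose a simple root exceeds $N$ at $\mu$, and let $Q$ be the corresponding maximal parabolic. Then only those $g$ with reduction in $Q$ contribute to \eqref{eq:Lterm}, and $t_\mu U_Q(\fo)t_\mu^{-1}\subset K_N$. So \eqref{eq:Lterm} vanishes by Step 1. Thus the sum defining $D_0$ is finite, and $D_0$ is an invariant distribution.

Now let $f$ be a function on $K_n/K_{3n}$. If $g$ contributes to \eqref{eq:Lterm}, its reduction is upper unitriangular with one Jordan block. This forces $\mu_1-\mu_2\ge n$ and $2\mu_2\ge n$, hence $2\mu_1\ge3n$. Then $t_\mu$ conjugates the integral points of the highest root group into $K_{3n}$, and \eqref{eq:Lterm} vanishes by \eqref{eq:cusp}. So $D_0$ satisfies (i).

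\smallskip\noindent{\it Step 3: comparison with characters.}
By \cite[Corollaire 3.9]{Ber84}, the Bernstein center contains an idempotent $z$ acting as $1$ on the irreducible representations with $K_1$-fixed vectors and as $0$ on the others. Each $\theta_L$ is invariant under a conjugate of $K_1$, so $D_0(f)=D_0(z*f)$.

Suppose $f\in C_c^\infty(K_1)$ is killed by all irreducible characters $\Theta_\pi$ with $\pi^{K_1}\ne0$. Then $z*f$ is killed by all irreducible characters. By Kazhdan's density theorem for split groups in positive characteristic \cite[Theorem B]{Kaz86}, it is a sum of commutators. Hence $D_0(f)=0$.

By \eqref{eq:EP} with $m=1$, the restriction of such a $\Theta_\pi$ to $K_1$ depends linearly on the finitely many functions $\theta_\tau$ on the finite groups $G_\tau/J_\tau$. These restrictions thus span a finite-dimensional space. It follows that $D_0$ agrees on $K_1$ with a finite combination $D$ of them.

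\smallskip\noindent{\it Step 4: an element $\gamma$.}
Let $j=4n+1$. Define $E_0=F(s)$ and $E=E_0(\gamma)$ by
\[
s^2+\varpi^js+\varpi^j=0,\qquad\gamma^2+s\gamma+1=0 .
\]
As $(\gamma+1)^2=s\gamma$, the element $\gamma+1$ has valuation $j/4$. So $E/F$ is separable and totally ramified of degree $4$. The involution of $E/E_0$ is $\bar\gamma=\gamma^{-1}$. Let $\lambda:E_0\to F$ be the coefficient of $s$ in the basis $1,s$, and put
\[
\langle v,v'\rangle=\lambda\bigl((v\bar v'+\bar vv')/s\bigr).
\]
In the $E_0$-basis $1,\gamma$, the argument of $\lambda$ is $v_0v_1'+v_1v_0'$. So this is a symplectic form on $E$, preserved by $\gamma$, and $\fo[\gamma]$ is self-dual.

We claim that $\theta_L(\gamma)\in\{0,1\}$ for all self-dual $L$. If $\theta_L(\gamma)\ne0$, then $L=v\,\fo[\gamma]$ for some $v$, by Nakayama's lemma. Self-duality means that $b=v\bar v$ lies in $\fo[s]^\times$. Write $b=b_0(1+as)$ with $b_0\in\fo^\times$ and $a\in\fo$, and let $a(0)\in k$ be the residue class of $a$. Then
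\[
\langle v,\gamma v\rangle=\lambda(b)=b_0a,\qquad\langle v,\gamma^2v\rangle=\lambda(sb)\equiv b_0\bmod\varpi ,
\]
so $\theta_L(\gamma)=\epsilon(a(0))$.

The element $y=(\gamma+1)/s$ generates $E/E_0$ and satisfies $y^2+y=s^{-1}$. Since $b$ is a norm from $E$, Schmid's formula \cite[XIV, \S5]{Ser79} gives $\epsilon(\Res_{E_0}(s^{-1}db/b))=1$. Now
\[
s^{-1}\frac{db}b=s^{-1}\frac{db_0}{b_0}+\frac a{1+as}\cdot\frac{ds}s+\frac{da}{1+as}.
\]
The first term has residue $\Res_F(\operatorname{Tr}_{E_0/F}(s^{-1})\,db_0/b_0)=0$, because $\operatorname{Tr}_{E_0/F}(s^{-1})=1$. The third term has no pole. The second has residue $j\,a(0)=a(0)$. So $\epsilon(a(0))=1$, which proves the claim. The value $1$ is attained at $L=\fo[\gamma]$.

\smallskip\noindent{\it Step 5: proof of (ii).}
Let $\fp_E$ be the maximal ideal of $E$. The dual lattice of $\fp_E^i$ is $\fp_E^{d-i}$ for a fixed $d$. This $d$ is even, since symplectic Gram determinants are squares. Identify $E$ with $F^4$ by a symplectic basis of the self-dual lattice $\fp_E^{d/2}$. Then $\gamma\in K_n$, because $\gamma+1\in\fp_E^{j}\subset\varpi^n\fo_E$.

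We show that every $\theta_L$ is constant on $\gamma K_{3j+1}$. Let $\mu$ be attached to $L$ as in Step 2. If both simple roots are at most $j$ at $\mu$, then $2\mu_1\le3j$. In this case $K_{3j+1}$ stabilizes $L$ and acts trivially on $L/\varpi L$.

Otherwise, any $g\in K$ stabilizing $L$ is $K$-conjugate to a matrix that is block triangular modulo $\varpi^{j+1}$. The characteristic polynomial of $g-1$ is then reducible modulo $\varpi^{j+1}$. But every monic quartic congruent modulo $\varpi^{j+1}$ to the characteristic polynomial of $\gamma-1$ has Newton polygon of pure slope $j/4$, and so is irreducible. In this case $\theta_L$ vanishes on $\gamma K_{3j+1}$.

As $3j+1=12n+4$, we conclude that
\[
D([\gamma K_{12n+4}])=\meas(K_{12n+4})\sum_L\theta_L(\gamma)>0 .\qedhere
\]
\end{proof}

We close by noting what is not done here. We have not determined the best constant $c$. We treat only the identity element, so the expansions at other semisimple elements and the comparison with degenerate Whittaker models, \cite[Corollaries 6 and 11]{Tsa25a}, are not extended to positive characteristic.

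\appendix
\section{Charts and lattice points}

\begin{lemma}\label{lem:chart}
\begin{enumerate}[label=(\roman*)]
\item Let $\cH$ be a smooth affine model of $\bG$ with Lie algebra $\fh$. Some chart maps $H_n$ onto $\varpi^n\fh$ for all $n\ge1$ and induces the canonical isomorphisms $\log$.
\item If $\kappa,\kappa'$ are charts and $\phi\in C_c^\infty(\fg)$, then $\phi_n\circ\kappa=\phi_n\circ\kappa'$ for large $n$.
\item For $\cU$ as in \S\ref{sec:unif}, there is an $S$-equivariant isomorphism of $\fo$-schemes $e:\fu\to\cU$ with $e(0)=1$ and $de_0=\mathrm{id}$. It preserves normalized measures, maps $\varpi^n\fu$ onto $K_n\cap U$, and is inverse to $\log$ modulo $\varpi^{2n}$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Lift a basis of the dual of $\fh$ to the augmentation ideal of $\fo[\cH]$. This gives a morphism $\cH\to\fh$ that is \'etale along the identity section. Hensel's lemma does the rest.

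(ii) Near $1$ we have $\|\kappa'(g)-\kappa(g)\|=O(\|\kappa(g)\|^2)$. For a fixed $k$, the function $\phi_n$ is supported on $\varpi^{n-k}\fk$ and invariant under $\varpi^{n+k}\fk$. On its support the error is $O(q^{-2n})$, which is invisible for large $n$.

(iii) The ring $A=\fo[\cU]$ is graded by $X^*(S)$. A cocharacter defining $\cU$ makes it non-negatively graded, with $A_0=\fo$ and augmentation ideal $\mathfrak a=A_{>0}$. Choose an $X^*(S)$-graded splitting of the surjection onto the free module $\mathfrak a/\mathfrak a^2$. By smoothness, the induced map $\operatorname{Sym}(\mathfrak a/\mathfrak a^2)\to A$ is bijective on the graded pieces of the $\mathfrak a$-adic filtration. This filtration is finite in each degree, so the map is an isomorphism. It defines $e$. The last assertions follow by reducing $e$ modulo powers of $\varpi$.
\end{proof}

The next lemma is a quantitative form of the classical rationality of lattice point generating functions; compare \cite{Bri88}.

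\begin{lemma}\label{lem:poly}
Let $\Lambda$ be a lattice and let $l_1,\dots,l_k:\Z\times\Lambda\to\Z$ be linear forms. Suppose that the first coordinate is positive on all non-zero points of the real cone $\Gamma=\{l_1,\dots,l_k\ge0\}$. Then there is a constant $c'$, depending only on the $l_i$, with the following property. Let $M\ge1$, let $\Pi=\{z:l_i(z)\ge b_i\text{ for all }i\}$ with $|b_i|\le M$, and let $\chi:\Z\times\Lambda\to\C^\times$ be a homomorphism. Then the finite sum
\[
s(j)=\sum_{\mu:\ (j,\mu)\in\Pi}\chi(j,\mu)
\]
agrees with an exponential polynomial for $j\ge c'M$.
\end{lemma}

\begin{proof}
The slices of $\Pi$ are bounded because $\Gamma$ meets $j=0$ only at the origin. Let $\rho_1,\dots,\rho_h$ be the primitive generators of the extreme rays of $\Gamma$. Their first coordinates $j_1,\dots,j_h$ are positive. For $A\subset\{1,\dots,h\}$ put $\rho_A=\sum_{a\in A}\rho_a$, and let $c_0$ be the largest of the numbers $l_i(\rho_A)$. Consider
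\[
W(z)=\sum_A(-1)^{|A|}[\Pi](z-\rho_A).
\]

Suppose $W(z)\ne0$. Then $z\in\Pi$, since $\Pi$ is stable under adding the $\rho_a$. Let $E=\{i:l_i(z)<b_i+c_0\}$. Only the inequalities indexed by $E$ can fail at a point $z-\rho_A$. If some $\rho_a$ were killed by all $l_i$ with $i\in E$, the terms of $W(z)$ would cancel in pairs. So the face of $\Gamma$ cut out by these $l_i$ is $\{0\}$.

It follows that the maximum of the forms $-l_i$ (all $i$) and $l_i$ ($i\in E$) is positive away from the origin. It is therefore bounded below by a positive multiple of a norm. At $z$ it is at most $M+c_0$. Hence $W$ vanishes at all points with first coordinate $j\ge c'M$, for a suitable $c'$.

Summing $\chi W$ over a slice gives
\[
\sum_A(-1)^{|A|}\chi(\rho_A)\,s\Bigl(j-\sum_{a\in A}j_a\Bigr)=0\qquad(j\ge c'M).
\]
This is a linear recurrence whose first and last coefficients are non-zero. Its solutions are exponential polynomials.
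\end{proof}

\begin{thebibliography}{Tsa25b}

\bibitem[AK07]{AK07} J. D. Adler and J. Korman, \emph{The local character expansion near a tame, semisimple element}, Amer. J. Math. \textbf{129} (2007).

\bibitem[BM97]{BM97} D. Barbasch and A. Moy, \emph{Local character expansions}, Ann. Sci. \'Ecole Norm. Sup. \textbf{30} (1997).

\bibitem[Ber84]{Ber84} J. Bernstein, \emph{Le ``centre'' de Bernstein} (r\'edig\'e par P. Deligne), in: Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem[BT65]{BT65} A. Borel and J. Tits, \emph{Groupes r\'eductifs}, Publ. Math. IH\'ES \textbf{27} (1965).

\bibitem[Bri88]{Bri88} M. Brion, \emph{Points entiers dans les poly\`edres convexes}, Ann. Sci. \'Ecole Norm. Sup. \textbf{21} (1988).

\bibitem[CGP15]{CGP15} B. Conrad, O. Gabber and G. Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge Univ. Press, 2015.

\bibitem[De02]{De02} S. DeBacker, \emph{Homogeneity results for invariant distributions of a reductive $p$-adic group}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002).

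\bibitem[Gan19]{Gan19} R. Ganapathy, \emph{Congruences of parahoric group schemes}, Algebra Number Theory \textbf{13} (2019), 1475--1499.

\bibitem[Gan22]{Gan22} R. Ganapathy, \emph{A Hecke algebra isomorphism over close local fields}, Pacific J. Math. \textbf{319} (2022), together with the author's published \emph{Correction} to that article.

\bibitem[HC99]{HC99} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, notes by S. DeBacker and P. J. Sally, Jr., Amer. Math. Soc., 1999.

\bibitem[HV24]{HV24} G. Henniart and M.-F. Vign\'eras, \emph{Representations of $GL_n(D)$ near the identity}, arXiv:2305.06581.

\bibitem[HV25]{HV25} G. Henniart and M.-F. Vign\'eras, \emph{Representations of $SL_2(F)$}, arXiv:2404.11188.

\bibitem[How74]{How74} R. Howe, \emph{The Fourier transform and germs of characters (case of $Gl_n$ over a $p$-adic field)}, Math. Ann. \textbf{208} (1974).

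\bibitem[KP23]{KP23} T. Kaletha and G. Prasad, \emph{Bruhat--Tits theory: a new approach}, Cambridge Univ. Press, 2023.

\bibitem[Kaz86]{Kaz86} D. Kazhdan, \emph{Representations of groups over close local fields}, J. Analyse Math. \textbf{47} (1986).

\bibitem[Lem04]{Lem04} B. Lemaire, \emph{Int\'egrabilit\'e locale des caract\`eres tordus de $GL_n(D)$}, J. Reine Angew. Math. \textbf{566} (2004).

\bibitem[Lem05]{Lem05} B. Lemaire, \emph{Int\'egrabilit\'e locale des caract\`eres de $SL_n(D)$}, Pacific J. Math. \textbf{222} (2005).

\bibitem[Lus84]{Lus84} G. Lusztig, \emph{Intersection cohomology complexes on a reductive group}, Invent. Math. \textbf{75} (1984).

\bibitem[Mc04]{Mc04} G. McNinch, \emph{Nilpotent orbits over ground fields of good characteristic}, Math. Ann. \textbf{329} (2004).

\bibitem[MS10]{MS10} R. Meyer and M. Solleveld, \emph{Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. \textbf{647} (2010).

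\bibitem[MS12]{MS12} R. Meyer and M. Solleveld, \emph{Characters and growth of admissible representations of reductive $p$-adic groups}, arXiv:0908.1489.

\bibitem[Rod85]{Rod85} F. Rodier, \emph{Int\'egrabilit\'e locale des caract\`eres du groupe $GL(n,k)$ o\`u $k$ est un corps local de caract\'eristique positive}, Duke Math. J. \textbf{52} (1985).

\bibitem[SS97]{SS97} P. Schneider and U. Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES \textbf{85} (1997).

\bibitem[Ser79]{Ser79} J.-P. Serre, \emph{Local fields}, Springer, 1979.

\bibitem[Tsa25a]{Tsa25a} C.-C. Tsai, \emph{Local characters of mod-$\ell$ representations of a $p$-adic reductive group}, arXiv:2510.20509 (numbering as in the version of October 2025).

\bibitem[Tsa25b]{Tsa25b} C.-C. Tsai, \emph{Local character expansion for mod-$\ell$ representations}, arXiv:2510.20510.

\bibitem[Tsa26]{Tsa26} C.-C. Tsai, \emph{On local integrability results for $p$-adic reductive groups}, arXiv:2604.15079.

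\bibitem[Vig96]{Vig96} M.-F. Vign\'eras, \emph{Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l\ne p$}, Birkh\"auser, 1996.

\bibitem[VW01]{VW01} M.-F. Vign\'eras and J.-L. Waldspurger, \emph{Premiers r\'eguliers de l'analyse harmonique mod $\ell$ d'un groupe r\'eductif $p$-adique}, J. Reine Angew. Math. \textbf{535} (2001).

\bibitem[Wit15]{Wit15} J. Witte, \emph{Nilpotent orbits: finiteness, separability and Howe's conjecture}, arXiv:1509.03128.

\bibitem[Yu15]{Yu15} J.-K. Yu, \emph{Smooth models associated to concave functions in Bruhat--Tits theory}, in: Autour des sch\'emas en groupes III, Panor. Synth\`eses \textbf{47}, Soc. Math. France, 2015.

\end{thebibliography}

\end{document}
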